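\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[top=2.7cm,bottom=2.7cm,left=2.5cm,right=2.5cm]{geometry}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}

\title[Amenability obstructions]{Amenability Obstructions for Self-Similar Groups and the Towers of Hanoi}
\author{Claude}
\date{Autonomous unpublished manuscript}

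\begin{document}

\begin{abstract}
We prove that the Hanoi Towers group on $k$ pegs is non-amenable for every
$k\geq4$, although it has no non-abelian free subgroup. This answers a
question raised by Grigorchuk and \v{S}uni\'c in 2006.

The result follows from a general obstruction to amenability. Using affine
actions on Hilbert spaces, we attach a conductance to each level of the tree
on which a finitely generated self-similar group acts. For self-replicating
regular branch groups, and for a wider class of weakly branch groups, a single
level of conductance greater than one forces non-amenability. We deduce a
criterion expressed by the spectral gaps of finite graphs.
\end{abstract}

\maketitle

\section{Introduction}

Groups generated by finite automata supply many of the known examples of
amenable groups that are not elementary amenable. Bartholdi and Vir\'ag proved
the amenability of the Basilica group by comparing a random walk with its
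sections \cite{BV}, and Kaimanovich developed their argument into the
``M\"unchhausen trick'' \cite{Kai}. Amenability is now known for bounded
automata \cite{BKN}, for automata of at most quadratic activity
\cite{JNS,AAV}, and for contracting groups whose limit space has conformal
dimension less than two \cite{MBNZ}. In each case the Schreier graphs of the
action are, in a suitable sense, poor conductors. The purpose of this paper is
to prove a result in the opposite direction.

Our starting point is the work of D'Angeli and Rodaro \cite{DR} on automata
in which an identity state can be reached from every state. They show that a
level-transitive group generated by such an automaton cannot be a non-abelian
free group, that the Cheeger constants of its level Schreier graphs tend to
zero, and that it does not have property~$(T)$. This excludes three familiar
reasons for non-amenability, and leaves amenability itself undecided.

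A classical family of automata of this kind comes from the Towers of Hanoi. A
position of the game on $k$ pegs is a word over $A=\{0,\ldots,k-1\}$, whose
$n$-th letter is the peg carrying the $n$-th smallest disk. The legal move
between the pegs $i$ and $j$ is the involution $a_{ij}$ which finds the first
letter belonging to $\{i,j\}$, if there is one, and replaces it by the other.
These involutions generate the \emph{Hanoi Towers group} $H^{(k)}$, introduced
by Grigorchuk and \v{S}uni\'c \cite{GS}. The group $H^{(3)}$ is generated by a
bounded automaton and is therefore amenable. The following question was left
open in \cite{GS}.

\begin{prob}
Let $k\geq4$. Is $H^{(k)}$ amenable? Does it contain a free subgroup of rank
two?
\end{prob}

The answer to both parts is negative. Our main result concerns the first.

\begin{theoremA}
The Hanoi Towers group $H^{(k)}$ is amenable if and only if $k\leq3$.
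\end{theoremA}

Theorem~A is a consequence of a general criterion. Let $G\leq\Aut(A^*)$ be a
self-similar group with a finite symmetric generating set $S$. If $G$ acts by
affine isometries on a real Hilbert space $V$, put
\[
 e_n(V):=\inf_{x:A^n\to V}\ \sum_{s\in S}\sum_{u\in A^n}
 \bigl\|s|_u\,x(u\cdot s)-x(u)\bigr\|^2 .
\]
In particular, $e_0(V)$ is the infimum of the total squared displacement of a
point of $V$ under the generators. The \emph{conductance} of the $n$-th level
is
\[
 \Lambda_n:=\inf\bigl\{e_n(V)/e_0(V):e_0(V)>0\bigr\}\in[0,\infty].
\]
The infimum runs over all affine actions, but lower bounds for $\Lambda_n$ can
be obtained from resistance estimates in one finite graph.

We call a self-replicating group $G$ \emph{pairwise branch} if it is regular
weakly branch and if, for any two distinct letters, the pairs of sections at
these letters of the elements fixing the first level form a subgroup of finite
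index in $G\times G$. Every self-replicating regular branch group has this
property.

\begin{theoremB}
Let $G$ be a finitely generated pairwise branch group. If $\Lambda_n>1$ for
some $n\geq1$, then $G$ is not amenable. More precisely, its action on the
orbit of a constant sequence is not extensively amenable.
\end{theoremB}

For $H^{(4)}$ we show that $\Lambda_n\geq(4/3)^n/96$. In general, large
conductance can be detected on the edges of the level Schreier graph whose
section is trivial. These are the edges used in \cite{DR} to produce
relations. Let $\lambda_n$ be the spectral gap of the graph that they form on
$A^n$.

\begin{theoremC}
Let $G$ be a pairwise branch group with a finite symmetric generating set $S$.
Assume that
\begin{enumerate}[label=(\alph*)]
 \item $\sum_{n\geq1}\bigl(|A|^n\lambda_n\bigr)^{-1/2}<\infty$; and
 \item for every $s\in S$, the number of pairs $(t,u)\in S\times A^n$ with
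       $t|_u=s$ tends to infinity with $n$.
\end{enumerate}
Then $G$ is not amenable.
\end{theoremC}

Condition (a) is far weaker than expansion. It allows the gaps to decay
exponentially, at any exponential rate slower than $|A|^{-n}$.

The proof of Theorem~B starts from an almost invariant random finite subset of
the boundary of the tree. Its failure to be invariant gives, after rescaling,
a cocycle. Commutation between subgroups with disjoint supports splits off
mutually orthogonal components of this cocycle, one for each vertex of a
level. If the level has large conductance, the component belonging to a single
vertex is close to a coboundary. After a small correction, the part of the
random set lying below that vertex is then more nearly invariant than the
original set. Iteration produces almost invariant random sets of bounded size
which contain a given point with probability at least one half, and this is
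impossible.

Several ingredients have a history. The construction of a cocycle by rescaling
almost invariant vectors goes back to Mok \cite{Mok} and Korevaar and Schoen
\cite{KS}. The treatment of commuting subgroups follows Shalom's decomposition
of the reduced cohomology of a product \cite{Sha}. The comparison between
$e_n$ and $e_0$ is an energy analogue of the comparison of random walks in
\cite{BV,Kai}. Extensive amenability was developed in \cite{JM,JNS,JMMS}. The
recent proof that Thompson's group $F$ is non-amenable \cite{OAI} has also
been cast as a failure of extensive amenability \cite{KL,Ju}. It rests on a
recursive colouring by points of a Hilbert space, and it is not used here.

The second part of the problem is easier. It follows from Nekrashevych's
alternative for free groups acting on rooted trees \cite{Nek10}, combined with
a counting argument of the type introduced by Szegedy \cite{Sze}.

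\begin{theoremD}
For every $k$, the group $H^{(k)}$ has no non-abelian free subgroup.
\end{theoremD}

Thus the six moves of the Towers of Hanoi on four pegs generate a residually
finite counterexample to the von Neumann--Day problem.

Section~\ref{sec:prelim} collects the notation.
Section~\ref{sec:cocycles} shows how a cocycle can be localized at one vertex.
Section~\ref{sec:criterion} contains the proofs of Theorems~B and~C, and
Section~\ref{sec:hanoi} those of Theorems~A and~D.

\section{Preliminaries}
\label{sec:prelim}

We fix our conventions on self-similar groups, affine actions, and finite
subsets of the boundary. General background can be found in \cite{Nek05}. We
write $[x,y]=xyx^{-1}y^{-1}$, and $K'$ denotes the derived subgroup of $K$.

\subsection{Actions on rooted trees}

Let $A$ be a finite alphabet with at least two letters, one of which is called
$0$. Automorphisms of the rooted tree $A^*$ act on the right. The
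\emph{section} $g|_u$ is defined by $(uv)\cdot g=(u\cdot g)(v\cdot g|_u)$, so
that
\[
 g|_{uv}=(g|_u)|_v,\qquad (gh)|_u=g|_u\,h|_{u\cdot g}.
\]
We denote by $g[u]$ the automorphism which sends $uv$ to $u(v\cdot g)$ and
fixes all words not beginning with $u$. For a subgroup $K$ we put
$K[u]:=\{k[u]:k\in K\}$.

A group $G\leq\Aut(A^*)$ is \emph{self-similar} if it contains all sections of
its elements. In that case
\[
 \theta_u:\Stab_G(u)\to G,\qquad \theta_u(g):=g|_u,
\]
is a homomorphism. The pointwise stabilizer of the first level is denoted by
$\Stab_G(A)$. A self-similar group is \emph{self-replicating} if it is
transitive on $A$ and every $\theta_a$, $a\in A$, is onto. By induction, it is
then transitive on every level and every $\theta_u$ is onto.

A self-replicating group $G$ is \emph{pairwise branch} if the following two
conditions hold.
\begin{enumerate}[label=(B\arabic*)]
 \item There is a normal subgroup $K\neq1$ of $G$ with $K[a]\leq K$ for every
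       $a\in A$.
 \item For all distinct $a,b\in A$, the homomorphism $g\mapsto(g|_a,g|_b)$
       maps $\Stab_G(A)$ onto a subgroup of finite index in $G\times G$.
\end{enumerate}
Condition (B1) gives $K[u]\leq K$ for every $u\in A^*$. A self-replicating
group is \emph{regular branch} if it has a subgroup $K$ of finite index with
$K[a]\leq K$ for every $a$. Such a group satisfies (B2). It also satisfies
(B1) for the normal closure of $K$, because the maps $\theta_a$ are onto.

\subsection{Affine actions}

All Hilbert spaces are real, and groups act on them on the left. An affine
isometric action has the form $gx=\pi(g)x+b(g)$, where $\pi$ is an orthogonal
representation and $b$ is a \emph{cocycle}, that is,
$b(gh)=b(g)+\pi(g)b(h)$. Expanding $b(gh)=b(hg)$ gives
\begin{equation}
 \label{eq:commuting}
 (1-\pi(g))\,b(h)=(1-\pi(h))\,b(g)\qquad\text{whenever }gh=hg.
\end{equation}
For a subgroup $Z$, we write $\Fix(Z)$ for the subspace of $\pi(Z)$-invariant
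vectors. We shall use the mean ergodic theorem in the following form: if
$\Fix(Z)=0$, then $0$ lies in the closed convex hull of every $\pi(Z)$-orbit.
Indeed, the unique vector of minimal norm in this hull is invariant.

\subsection{Finite subsets of the boundary}
\label{subsec:subsets}

Let $G$ be self-similar, with a finite symmetric generating set $S$. Let
$o=000\cdots\in A^{\mathbb N}$ and $X:=o\cdot G$. Deleting the first letter of
$o\cdot g$ gives $o\cdot g|_0$, so $X$ is closed under the shift. Let $\Omega$
be the set of finite subsets of $X$, and let $\Omega_m$ consist of those with
at most $m$ elements. For $\omega\in\Omega$, $g\in G$ and $u\in A^*$, put
\[
 g\omega:=\{x:x\cdot g\in\omega\},\qquad \omega|_u:=\{x:ux\in\omega\}.
\]
The first formula defines a left action of $G$. Both operations preserve
$\Omega_m$, and
\begin{equation}
 \label{eq:set-sections}
 (g\omega)|_u=g|_u\bigl(\omega|_{u\cdot g}\bigr).
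\end{equation}
The group acts on $\ell^2(\Omega_m)$ by $(gf)(\omega)=f(g^{-1}\omega)$. For
$f\in\ell^2(\Omega_m)$ we set
\[
 \varepsilon(f):=\Bigl(\sum_{s\in S}\|sf-f\|^2\Bigr)^{1/2},
 \qquad
 p(f):=\sum_{\omega\ni o}f(\omega)^2 .
\]

The action of $G$ on $X$ is \emph{extensively amenable} if $\Omega$ carries a
$G$-invariant mean which, for every finite subset of $X$, gives full weight to
the sets containing it. Every action of an amenable group is extensively
amenable \cite[Lemma~2.1]{JMMS}.

\begin{lemma}
\label{lem:initial-vector}
Assume that the action of $G$ on $X$ is extensively amenable. For every
$\delta>0$ there exist $m$ and a unit vector $f\in\ell^2(\Omega_m)$ with
$\varepsilon(f)\leq\delta$ and $p(f)=1$.
\end{lemma}

\begin{proof}
The invariant mean is a weak$^*$ limit of finitely supported probability
measures concentrated on $\{\omega:o\in\omega\}$. By Day's convexity argument,
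there are such measures $\mu$ for which $\sum_{s\in S}\|s\mu-\mu\|_1$ is
arbitrarily small. Take $f=\sqrt\mu$, and use
$\|sf-f\|^2\leq\|s\mu-\mu\|_1$.
\end{proof}

For $u\in A^*$, the \emph{marginal} of $f\in\ell^2(\Omega_m)$ at $u$ is the
function $M_uf\in\ell^2(\Omega_m)$ given by
\[
 (M_uf)(\eta):=\Bigl(\sum_{\omega:\ \omega|_u=\eta}f(\omega)^2\Bigr)^{1/2}.
\]

\begin{lemma}
\label{lem:marginal}
Let $u=0^n$ and $f\in\ell^2(\Omega_m)$. Then $\|M_uf\|=\|f\|$ and
$p(M_uf)=p(f)$. Moreover, for every $g\in\Stab_G(u)$,
\[
 \bigl\|g|_u\,M_uf-M_uf\bigr\|\leq\|gf-f\|.
\]
\end{lemma}

\begin{proof}
The first equality is clear. The second holds because $o\in\omega$ if and only
if $o\in\omega|_u$. The triangle inequality, applied on each fibre of
$\omega\mapsto\omega|_u$, shows that $M_u$ is $1$-Lipschitz. Finally,
\eqref{eq:set-sections} gives $M_u(gf)=g|_u\,M_uf$ when $g$ fixes $u$.
\end{proof}

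\section{Section homomorphisms and cocycles}
\label{sec:cocycles}

In this section $G$ is a self-similar group with a finite symmetric generating
set $S$. We show that, on a level of large conductance, every cocycle is close
to a coboundary on commutators supported below one vertex. We also show that
the sections of these commutators recover $G$ up to finite index.

\subsection{The conductance of a level}

Given an affine isometric action of $G$ on $V$ and a map $x:A^n\to V$, put
\[
 E_n(x):=\sum_{s\in S}\sum_{u\in A^n}\bigl\|s|_u\,x(u\cdot s)-x(u)\bigr\|^2 .
\]
Thus $e_n(V)=\inf_xE_n(x)$. A real number $\Lambda\geq0$ satisfies
$\Lambda\leq\Lambda_n$ exactly when $e_n(V)\geq\Lambda\,e_0(V)$ for every $V$.

\begin{lemma}
\label{lem:supermultiplicative}
If $\Lambda_n>1$ for some $n$, then $\sup_n\Lambda_n=\infty$.
\end{lemma}

\begin{proof}
The formula $(gx)(u):=g|_u\,x(u\cdot g)$ defines an affine isometric action on
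the Hilbert space $V^{A^m}$. It satisfies $e_0(V^{A^m})=e_m(V)$ and
$e_n(V^{A^m})=e_{n+m}(V)$. If $1<c<\Lambda_n$, it follows that
$e_{n+m}(V)\geq c\,e_m(V)$ for all $m$ and $V$. Hence $\Lambda_{jn}\geq c^j$
for every $j$.
\end{proof}

\subsection{Sections of commutators}

For the rest of the section, $G$ is pairwise branch and $K$ is as in (B1).

\begin{lemma}
\label{lem:finite-index}
There exists $r\geq1$ such that, for $w=0^r$, the subgroup
$\theta_w\bigl(\Stab_{K'}(w)\bigr)$ has finite index in $G$.
\end{lemma}

\begin{proof}
Choose $1\neq k\in K$ and a vertex $y$ moved by $k$. Conjugation by $k$ moves
the support of $k[y]\in K$ to a disjoint subtree. Hence $K'\neq1$.

Let $r$ be the first level on which $K'$ acts non-trivially, and put
$v=0^{r-1}$. Then $K'$ fixes $v$. Since $K'$ is normal and $G$ is transitive
on $A^r$, the subgroup $K'$ has no fixed point on $A^r$. Therefore
$R:=\theta_v(K')$ contains an element $h$ with $a:=0\cdot h\neq0$. Moreover
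$R$ is normal in $G$, because $\theta_v$ is onto.

Let $g\in\Stab_G(A)$ satisfy $g|_a=1$. The commutator $[g,h]$ belongs to $R$
and fixes the first level, and
\[
 [g,h]|_0=g|_0\;h|_0\;(g|_a)^{-1}\,(h|_0)^{-1}=g|_0 .
\]
Thus $g|_0\in\theta_w(\Stab_{K'}(w))$. By (B2), the elements $g|_0$ obtained
in this way form a subgroup of finite index in $G$.
\end{proof}

\subsection{Localizing a cocycle at one vertex}

The next proposition is the main step. Its bound depends on the word length of
$k$, and not on that of $k[u]$, which may be much larger.

\begin{prop}
\label{prop:localization}
Let $u\in A^n$, and let $\Lambda$ be a real number with
$0<\Lambda\leq\Lambda_n$. Let $\pi$ be an orthogonal representation of $G$ on
$V$, and let $b$ be a cocycle for $\pi$ with $\sum_{s\in S}\|b(s)\|^2\leq1$.
For every $L\geq1$ there exists $v\in V$ such that
\[
 \bigl\|b(k[u])+\pi(k[u])v-v\bigr\|\leq\frac{2L}{\sqrt\Lambda}
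\]
for all $k\in K'$ of word length at most $L$ with respect to $S$.
\end{prop}

\begin{proof}
We attach a subspace to each vertex of the level, bound the component of $b$
in the subspace attached to $u$, and then dispose of the other components.

\smallskip
\emph{Step 1: orthogonal subspaces.}
For $y\in A^n$ put $Z_y:=\ker\theta_y$. The group $Z_y$ fixes the subtree
$yA^*$ pointwise, so it commutes with $K[y]$. Hence $\Fix(Z_y)$ is invariant
under $K[y]$. Let $V_y$ be the orthogonal complement of
$\Fix(Z_y)\cap\Fix(K[y])$ in $\Fix(Z_y)$, and let $Q_y$ be the orthogonal
projection onto $V_y$.

The subspace $V_y$ is $K[y]$-invariant and contains no non-zero $K[y]$-fixed
vector. It is therefore orthogonal to $\Fix(K[y])$. If $y'\neq y$, then
$K[y]\leq Z_{y'}$, so $V_{y'}\subseteq\Fix(K[y])$. Thus the subspaces $V_y$
are mutually orthogonal, and
\begin{equation}
 \label{eq:bessel}
 \sum_{s\in S}\sum_{y\in A^n}\|Q_yb(s)\|^2\leq1 .
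\end{equation}
For $g\in G$ we have $gZ_{y\cdot g}g^{-1}=Z_y$. Since $K$ is normal, we also
have $gK[y\cdot g]g^{-1}=K[y]$. Consequently
\begin{equation}
 \label{eq:equivariance}
 Q_y\,\pi(g)=\pi(g)\,Q_{y\cdot g}.
\end{equation}

\smallskip
\emph{Step 2: the component in $V_u$.}
By \eqref{eq:equivariance}, the formula
\[
 \alpha(h)x:=\pi(h)x+Q_ub(h)
\]
defines an affine isometric action of $\Stab_G(u)$ on $V_u$. We claim that
$Z_u$ acts trivially. Its linear part is trivial by the definition of $V_u$.
For $z\in Z_u$ and $k\in K$, equation \eqref{eq:commuting} gives
\[
 (1-\pi(k[u]))\,Q_ub(z)=(1-\pi(z))\,Q_ub(k[u])=0 .
\]
So $Q_ub(z)$ is a $K[u]$-fixed vector of $V_u$, and it vanishes. This proves
the claim. Since $\theta_u$ is onto, there is an affine isometric action
$\beta$ of $G$ on $V_u$ with $\alpha=\beta\circ\theta_u$.

For each $y\in A^n$ choose $g_y\in G$ with $u\cdot g_y=y$ and $g_y|_u=1$. This
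is possible because $G$ is transitive on $A^n$ and $\theta_u$ is onto. Define
$x:A^n\to V_u$ by $x(y):=Q_ub(g_y)$.

Let $s\in S$ and $y\in A^n$. The element $h:=g_y\,s\,g_{y\cdot s}^{-1}$ fixes
$u$ and has section $s|_y$ there. Applying $Q_ub$ to the equality
$h\,g_{y\cdot s}=g_y\,s$, we obtain
\[
 \beta(s|_y)\,x(y\cdot s)=x(y)+Q_u\pi(g_y)b(s)=x(y)+\pi(g_y)Q_yb(s).
\]
By \eqref{eq:bessel}, the map $x$ has energy $E_n(x)\leq1$ for the action
$\beta$. Hence $e_0(V_u)\leq1/\Lambda$. Choose $v_0\in V_u$ with
$\sum_{s\in S}\|\beta(s)v_0-v_0\|^2\leq2/\Lambda$.

Let $F$ be the finite set of elements of $K'$ of length at most $L$. For
$k\in F$ we have $\alpha(k[u])=\beta(k)$, and therefore
\begin{equation}
 \label{eq:own-component}
 \bigl\|Q_ub(k[u])+\pi(k[u])v_0-v_0\bigr\|
 =\|\beta(k)v_0-v_0\|\leq L\sqrt{2/\Lambda}.
\end{equation}

\smallskip
\emph{Step 3: the other components.}
There is an orthogonal decomposition
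\[
 V=V_u\oplus W_1\oplus W_2,\qquad
 W_1:=\Fix(Z_u)\cap\Fix(K[u]),\qquad W_2:=\Fix(Z_u)^\perp,
\]
into $\Stab_G(u)$-invariant subspaces. Let $b_1$ and $b_2$ be the components
of $b$ in $W_1$ and $W_2$. The group $K[u]$ acts trivially on $W_1$, so the
restriction of $b_1$ to $K[u]$ is a homomorphism to an abelian group. It
vanishes on $K'[u]$.

The group $Z_u$ has no non-zero fixed vector in $W_2^F$. Apply the mean
ergodic theorem to the vector $(b_2(k[u]))_{k\in F}$. It gives a finite convex
combination $P=\sum_{z\in Z_u}c_z\pi(z)$ with
\[
 \|Pb_2(k[u])\|\leq L/\sqrt\Lambda\qquad(k\in F).
\]
Put $v_2:=\sum_zc_zb_2(z)$. By \eqref{eq:commuting},
$(1-\pi(k[u]))v_2=(1-P)b_2(k[u])$, that is,
\[
 b_2(k[u])+\pi(k[u])v_2-v_2=Pb_2(k[u]).
\]
Together with \eqref{eq:own-component}, this shows that $v:=v_0+v_2$ satisfies
the required estimate, even with $\sqrt3$ in place of $2$.
\end{proof}

\section{A conductance criterion for non-amenability}
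\label{sec:criterion}

We now apply Proposition~\ref{prop:localization} to the spaces
$\ell^2(\Omega_m)$ of Section~\ref{subsec:subsets}. It allows us to halve the
invariance defect of a vector without increasing $m$.

\subsection{Improving an almost invariant vector}

\begin{prop}
\label{prop:improvement}
Let $G$ be a finitely generated pairwise branch group with
$\sup_n\Lambda_n=\infty$. There exists $\varepsilon_0>0$ with the following
property. For every $m$ and every unit vector $f\in\ell^2(\Omega_m)$ with
$\varepsilon(f)\leq\varepsilon_0$, there is a unit vector
$\tilde f\in\ell^2(\Omega_m)$ such that
\[
 \varepsilon(\tilde f)\leq\tfrac12\,\varepsilon(f),
 \qquad
 p(\tilde f)\geq p(f)-\sqrt{\varepsilon(f)} .
\]
\end{prop}

\begin{proof}
We first fix some data depending only on $G$ and $S$. Let $w=0^r$ be given by
Lemma~\ref{lem:finite-index}, and put $N:=\theta_w(\Stab_{K'}(w))$. Let
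$t_1,\ldots,t_q$ represent the left cosets of $N$ in $G$. For each $s\in S$
there are a permutation $\tau_s$ of $\{1,\ldots,q\}$ and elements
$h_{s,i}\in N$ such that
\[
 s\,t_i=t_{\tau_s(i)}\,h_{s,i}.
\]
Choose $k_{s,i}\in K'$ fixing $w$ with $k_{s,i}|_w=h_{s,i}$, and let $L\geq1$
bound the word lengths of all the $k_{s,i}$. Put $\Lambda:=64|S|L^2$, choose
$n$ with $\Lambda_n\geq\Lambda$, and let $u=0^n$.

If $\varepsilon(f)=0$, we may take $\tilde f=f$. So, if the proposition fails,
there are unit vectors $f_j\in\ell^2(\Omega_{m_j})$, $j\geq1$, with
$0<\varepsilon_j:=\varepsilon(f_j)\to0$, none of which admits a suitable
$\tilde f$. Let $\mathcal U$ be a non-principal ultrafilter on the indices,
and let $V$ be the ultraproduct of the Hilbert spaces $\ell^2(\Omega_{m_j})$.
It carries an orthogonal representation $\pi$ of $G$. For each $g\in G$, the
sequence
\[
 \Bigl(\frac{gf_j-f_j}{\varepsilon_j}\Bigr)_j
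\]
is bounded by the word length of $g$, so it defines a vector $b(g)\in V$. The
map $b$ is a cocycle, and $\sum_{s\in S}\|b(s)\|^2=1$.

Let $v$ be given by Proposition~\ref{prop:localization}. Represent it by a
bounded sequence $(v_j)$, and put $\varphi_j:=f_j+\varepsilon_jv_j$. For every
$g\in G$, the vector $b(g)+\pi(g)v-v$ is represented by the sequence
$(g\varphi_j-\varphi_j)/\varepsilon_j$. Hence there is an infinite set of
indices $j$ for which
\begin{equation}
 \label{eq:corrected}
 \bigl\|k_{s,i}[u]\,\varphi_j-\varphi_j\bigr\|
 \leq\frac{3L}{\sqrt\Lambda}\,\varepsilon_j
 \qquad\text{for all }s\text{ and }i .
\end{equation}
We restrict attention to these indices. The constants implicit in
$O(\varepsilon_j)$ below do not depend on $j$.

Put
\[
 \xi_j:=M_{uw}\varphi_j,\qquad \psi_j:=\frac1q\sum_{i=1}^qt_i\xi_j .
\]
Both belong to $\ell^2(\Omega_{m_j})$. The element $k_{s,i}[u]$ fixes $uw$ and
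has section $h_{s,i}$ there. By Lemma~\ref{lem:marginal} and
\eqref{eq:corrected}, we have
$\|h_{s,i}\xi_j-\xi_j\|\leq3L\varepsilon_j/\sqrt\Lambda$. Since
\[
 s\psi_j-\psi_j=\frac1q\sum_{i=1}^qt_{\tau_s(i)}\bigl(h_{s,i}\xi_j-\xi_j\bigr),
\]
it follows that
\begin{equation}
 \label{eq:gain}
 \varepsilon(\psi_j)\leq\frac{3L\sqrt{|S|}}{\sqrt\Lambda}\,\varepsilon_j
 =\frac38\,\varepsilon_j .
\end{equation}

It remains to control $\|\psi_j\|$ and $p(\psi_j)$. For every fixed $g\in G$
we have $\|g\varphi_j-\varphi_j\|=O(\varepsilon_j)$. Each $t_i$ is the section
at $uw$ of an element fixing $uw$, so Lemma~\ref{lem:marginal} gives
$\|t_i\xi_j-\xi_j\|=O(\varepsilon_j)$. Hence
$\|\psi_j-\xi_j\|=O(\varepsilon_j)$. The same lemma gives
$\|\xi_j\|=\|\varphi_j\|$ and $p(\xi_j)=p(\varphi_j)$. Since
$\|\varphi_j-f_j\|=O(\varepsilon_j)$, we conclude that
\[
 \|\psi_j\|=1+O(\varepsilon_j),\qquad p(\psi_j)=p(f_j)+O(\varepsilon_j).
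\]
In view of \eqref{eq:gain}, the unit vector $\psi_j/\|\psi_j\|$ has both
required properties when $j$ is large. This contradicts the choice of $f_j$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
After renaming the letters, the constant sequence is $o$. By
Lemma~\ref{lem:supermultiplicative}, Proposition~\ref{prop:improvement}
applies. Suppose that the action on $X=o\cdot G$ is extensively amenable.
Lemma~\ref{lem:initial-vector} provides $m$ and a unit vector
$f_0\in\ell^2(\Omega_m)$ with $p(f_0)=1$ and
$\varepsilon(f_0)\leq\min\{\varepsilon_0,1/64\}$.

Repeated use of Proposition~\ref{prop:improvement} gives unit vectors
$f_j\in\ell^2(\Omega_m)$, all with the same $m$, such that
\[
 \varepsilon(f_j)\leq2^{-j}\varepsilon(f_0),
 \qquad
 p(f_j)\geq1-\frac18\sum_{i\geq0}2^{-i/2}\geq\frac12 .
\]
The orbit $X$ is infinite, because $G$ is transitive on every level. Choose
$g_1,\ldots,g_{2m+1}\in G$ such that the points $o\cdot g_i$ are distinct. We
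have $p(g_if_j)=\sum_{\omega\ni o\cdot g_i}f_j(\omega)^2$. Every
$\omega\in\Omega_m$ has at most $m$ elements, so
\[
 \sum_{i=1}^{2m+1}p(g_if_j)\leq m .
\]
On the other hand, $\|g_if_j-f_j\|\to0$ for each $i$. The lower limit of the
left-hand side is therefore at least $(2m+1)/2$, a contradiction. Thus the
action is not extensively amenable, and $G$ is not amenable.
\end{proof}

\begin{cor}
\label{cor:simple}
Under the hypotheses of Theorem~B, the reduced $C^*$-algebra of $G$ is simple.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:finite-index}, a subgroup of $K$ maps onto a subgroup of
finite index in $G$. Hence $K$ is non-amenable, and so is $K[u]$ for every
vertex $u$. Le Boudec and Matte Bon \cite{LBMB} proved that a countable group
of homeomorphisms of a Hausdorff space is $C^*$-simple if, for every non-empty
open set, the subgroup of elements supported in that set is non-amenable. This
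applies to the action on $A^{\mathbb N}$.
\end{proof}

\subsection{Section-trivial edges}

For a map $x$ from $A^n$ to a Hilbert space, let $\bar x$ be its mean, and put
\[
 D_n(x):=\sum_{s\in S}\ \sum_{u\in A^n:\ s|_u=1}\|x(u\cdot s)-x(u)\|^2 .
\]
This is the part of $E_n(x)$ carried by the edges with trivial section. The
spectral gap $\lambda_n$ is the largest constant such that
\begin{equation}
 \label{eq:poincare}
 \lambda_n\sum_{u\in A^n}\|x(u)-\bar x\|^2\leq D_n(x)
\end{equation}
for all real-valued $x$. Summing over coordinates, we see that
\eqref{eq:poincare} also holds for maps to a Hilbert space. Theorem~C follows
from Theorem~B and the next proposition.

\begin{prop}
\label{prop:gap}
Let $G$ be a self-similar group with a finite symmetric generating set $S$
satisfying conditions \textup{(a)} and \textup{(b)} of Theorem~C. Then
$\Lambda_n\to\infty$.
\end{prop}

\begin{proof}
Put $d:=|A|$. Fix an affine isometric action on $V$ and a map $x:A^n\to V$.
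For $0\leq j\leq n$, call the sets $A^jz$, with $z\in A^{n-j}$, the
\emph{$j$-blocks}, and write $x^z(y):=x(yz)$ for $y\in A^j$. If $s|_y=1$, then
$(yz)\cdot s=(y\cdot s)z$ and $s|_{yz}=1$. Hence
\begin{equation}
 \label{eq:blocks}
 \sum_{z\in A^{n-j}}D_j(x^z)\leq D_n(x)\leq E_n(x).
\end{equation}
Let $x_j(u)$ be the mean of $x$ on the $j$-block containing $u$, so that
$x_0=x$ and $x_n=\bar x$. For $j\geq1$ and $u\in A^jz$, convexity and
\eqref{eq:poincare} give
\[
 \|x_{j-1}(u)-x_j(u)\|^2\leq\frac{D_j(x^z)}{d^{j-1}\lambda_j}.
\]
Suppose that a probability measure $\nu$ on $A^n$ gives mass at most
$\kappa_j$ to every $j$-block, for each $j$. Integrating the last inequality,
using \eqref{eq:blocks}, and summing over $j$, we get
\begin{equation}
 \label{eq:spread}
 \Bigl\|\int x\,d\nu-\bar x\Bigr\|
 \leq E_n(x)^{1/2}\sum_{j=1}^n
 \Bigl(\frac{\kappa_j}{d^{j-1}\lambda_j}\Bigr)^{1/2}.
\end{equation}

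For $s\in S$ let $T_s:=\{(t,u)\in S\times A^n:t|_u=s\}$, and put
$N_n:=\min_s|T_s|$. By (b), $N_n\to\infty$. Let $x_s^-$ and $x_s^+$ be the
means of $x(u)$ and $x(u\cdot t)$ over $(t,u)\in T_s$. Since the action is
affine, convexity gives
\[
 \|s\,x_s^+-x_s^-\|^2\leq E_n(x)/N_n .
\]
The distributions of $u$ and of $u\cdot t$ both satisfy the hypothesis of
\eqref{eq:spread} with $\kappa_j=\min\{1,|S|d^j/N_n\}$. For these values, let
$\delta_n$ be the sum on the right of \eqref{eq:spread}. By (a) and dominated
convergence, $\delta_n\to0$. Finally,
\[
 \|s\bar x-\bar x\|
 \leq\|\bar x-x_s^+\|+\|s\,x_s^+-x_s^-\|+\|x_s^--\bar x\|
 \leq\bigl(N_n^{-1/2}+2\delta_n\bigr)E_n(x)^{1/2}.
\]
Thus $e_0(V)\leq|S|\,(N_n^{-1/2}+2\delta_n)^2\,e_n(V)$ for every $V$.
\end{proof}

\begin{rem}
The branching hypothesis cannot be omitted from Theorems~B and~C. The product
of three binary adding machines is a self-replicating action of $\mathbb Z^3$
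over an alphabet of eight letters. For the standard generators, the
section-trivial edges of the $n$-th level form a cubic grid of side $2^n$, so
$|A|^n\lambda_n$ has order $2^n$. Each generator occurs $4^n$ times as a
section. Hence $\Lambda_n\to\infty$, although the group is abelian.
\end{rem}

\section{Application to the Hanoi Towers groups}
\label{sec:hanoi}

The generator $a_{ij}$ of $H^{(k)}$ acts on the first level as the
transposition $(i\,j)$, and
\[
 a_{ij}|_i=a_{ij}|_j=1,\qquad a_{ij}|_l=a_{ij}\quad(l\neq i,j).
\]
Generators corresponding to disjoint pairs of pegs commute. For a set of pegs
$J$, let $H_J:=\langle a_{ij}:i,j\in J\rangle$. This group leaves the letters
outside $J$ in place, and acts on the subword formed by the remaining letters
as the Hanoi Towers group on $J$. Therefore
\begin{equation}
 \label{eq:parabolic}
 H_J\simeq H^{(|J|)},
\end{equation}
where the right-hand side is trivial for $|J|\leq1$. In the next two
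subsections, $A=\{0,1,2,3\}$, $G=H^{(4)}$, and $S$ consists of the six
involutions $a_{ij}$.

\subsection{Branching on four pegs}

\begin{prop}
\label{prop:hanoi-branch}
The group $G=H^{(4)}$ is pairwise branch, with $K=G''$.
\end{prop}

\begin{proof}
The group $G$ induces $\Sym(A)$ on the first level. In particular $G''\neq1$.
The quotient $G/G'$ is a finite elementary abelian $2$-group.

Let $i,j$ be distinct non-zero letters. The element $a_{ij}$ fixes $0$ with
section $a_{ij}$, and $a_{0i}a_{0j}a_{0i}$ fixes $0$ with section $a_{0j}$.
Thus $\theta_0$ is onto. The element $a_{0i}a_{ij}a_{0j}$ fixes $0$ with
trivial section and induces $(i\,j)$ on $A$. Multiplying by such elements, we
can make any element of $\Stab_G(0)$ fix the whole first level without
changing its section at $0$. By symmetry between the pegs,
\begin{equation}
 \label{eq:level-onto}
 \theta_i\bigl(\Stab_G(A)\bigr)=G\qquad(i\in A).
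\end{equation}
In particular, $G$ is self-replicating.

For distinct $i,j\in A$, put
\[
 R_{ij}:=\bigl\{y|_i:\ y\in G'\cap\Stab_G(A),\ \
 y|_l=1\text{ for }l\neq i,j\bigr\}.
\]
By \eqref{eq:level-onto}, this is a normal subgroup of $G$. We claim that it
contains $G'$.

Let $a=a_{01}$, $b=a_{12}$ and $c=a_{02}$. Following each letter through the
word $abac$, we find that this element fixes the first level, and that its
sections at $0,1,2,3$ are
\[
 a,\qquad bc,\qquad a,\qquad abac .
\]
Hence $(abac)^2\in G'$ has trivial sections at $0$ and $2$, and section
$(bc)^2=[b,c]$ at $1$. Conjugating by an element that induces a suitable
permutation of $A$, we see that $R_{ij}$ contains a conjugate of $[b,c]$. By
symmetry, it contains a conjugate of the commutator of any two generators that
share one peg. All other pairs of generators commute, and the claim follows.

Now let $i,j,l$ be distinct letters. Since $R_{il}\geq G'$, every $g\in G'$ is
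the section at $i$ of an element of $\Stab_G(A)$ with trivial section at $j$.
The same holds with $i$ and $j$ exchanged. So the image in (B2) contains
$G'\times G'$, which has finite index.

Finally, let $g,h\in G'$. Choose elements $y,y'\in G'$ witnessing that
$g\in R_{ij}$ and $h\in R_{il}$. At every letter other than $i$, at least one
of them has trivial section. Hence $[y,y']=[g,h][i]$, and this element belongs
to $G''$. Thus $G''[i]\leq G''$, which is (B1).
\end{proof}

\subsection{Conductance on four pegs}

A generator $a_{ij}$ moves a word $u$ precisely when $u$ contains $i$ or $j$,
and then $a_{ij}|_u=1$. Otherwise it fixes $u$ with section $a_{ij}$. Write
$I(a_{ij}):=A\setminus\{i,j\}$. For an affine isometric action on $V$ and a
map $x:A^n\to V$, we therefore have
\begin{equation}
 \label{eq:hanoi-energy}
 E_n(x)=2\,\mathcal D(x)+\sum_{s\in S}\ \sum_{u\in I(s)^n}\|s\,x(u)-x(u)\|^2 .
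\end{equation}
Here $\mathcal D(x)$ is the sum of $\|x(u)-x(u')\|^2$ over the unordered pairs
of positions that differ by one legal move. For a two-element set
$I\subseteq A$, let $x_I$ be the mean of $x$ on $I^n$.

\begin{lemma}
\label{lem:hanoi-resistance}
If $I,J\subseteq A$ are two-element sets with $|I\cap J|=1$, then
\[
 \|x_I-x_J\|^2\leq\rho_n\,\mathcal D(x),
 \qquad \rho_n:=(3/4)^n-2^{-n}.
\]
\end{lemma}

\begin{proof}
We argue by induction on $n$. For $n=0$ both sides vanish. Let $n\geq1$. By
symmetry, assume $I=\{0,1\}$ and $J=\{0,2\}$, and put $B=\{0,3\}$. For
$l\in A$, define $x^l:A^{n-1}\to V$ by $x^l(u):=x(ul)$. Separating the
positions according to the peg of the largest disk gives
\[
 2(x_I-x_J)=(x^0_I-x^0_J)+(x^1_I-x^1_B)+(x^1_B-x^2_B)+(x^2_B-x^2_J).
\]
By induction, the first, second and fourth terms have squared norm at most
$\rho_{n-1}\mathcal D(x^l)$, for $l=0,1,2$ respectively.

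For $u\in B^{n-1}$, the positions $u1$ and $u2$ differ by a legal move of the
largest disk. Let $\mathcal D_*$ be the contribution of these $2^{n-1}$ pairs
to $\mathcal D(x)$. By convexity, the third term has squared norm at most
$2^{1-n}\mathcal D_*$.

The four sets of pairs involved are disjoint, so
\[
 \mathcal D(x^0)+\mathcal D(x^1)+\mathcal D(x^2)+\mathcal D_*\leq\mathcal D(x).
\]
The triangle and Cauchy--Schwarz inequalities now give
\[
 \|x_I-x_J\|^2\leq\tfrac14\bigl(3\rho_{n-1}+2^{1-n}\bigr)\mathcal D(x)
 =\rho_n\,\mathcal D(x).\qedhere
\]
\end{proof}

\begin{prop}
\label{prop:hanoi-conductance}
For $H^{(4)}$ we have $\Lambda_n\geq(4/3)^n/96$ for every $n$.
\end{prop}

\begin{proof}
Let $x:A^n\to V$ and put $z:=x_{\{0,1\}}$. At most two applications of
Lemma~\ref{lem:hanoi-resistance} give
$\|x_I-z\|\leq2(\rho_n\mathcal D(x))^{1/2}$ for every two-element set $I$.
Hence, for $s\in S$,
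\begin{align*}
 \|sz-z\|^2
 &\leq2\,\|s\,x_{I(s)}-x_{I(s)}\|^2+32\rho_n\mathcal D(x)\\
 &\leq2^{1-n}\sum_{u\in I(s)^n}\|s\,x(u)-x(u)\|^2+32\rho_n\mathcal D(x),
\end{align*}
where the second line follows by convexity. Summing over the six generators
and comparing with \eqref{eq:hanoi-energy}, we obtain
$e_0(V)\leq96\,(3/4)^nE_n(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Propositions~\ref{prop:hanoi-branch} and~\ref{prop:hanoi-conductance} show
that $H^{(4)}$ satisfies the hypotheses of Theorem~B, so it is not amenable.
By \eqref{eq:parabolic}, it embeds in $H^{(k)}$ for every $k\geq4$.

For $k\leq3$, each generator has at most one non-trivial section on each
level. Groups generated by finite automata with a bounded number of
non-trivial sections per level are amenable \cite{BKN}.
\end{proof}

By Corollary~\ref{cor:simple}, the group $H^{(4)}$ is also $C^*$-simple.

\subsection{Free subgroups}

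We return to an arbitrary number $k\geq2$ of pegs. The subexponential growth
of Schreier graphs of $H^{(k)}$ was observed in \cite{GS}. We need it for all
orbits, so we include a proof, which is a variant of Szegedy's argument
\cite{Sze}.

\begin{lemma}
\label{lem:growth}
There is a constant $C_k$ such that, for every $r\geq2$, every ball of radius
$r$ in a Schreier graph of the action of $H^{(k)}$ on $A^{\mathbb N}$ has at
most $\exp\bigl(C_k(\log r)^{k-2}\bigr)$ vertices.
\end{lemma}

\begin{proof}
Let $m_k(r)$ be the largest number of distinct disks that can be moved by at
most $r$ legal moves on $k$ pegs, starting from any position. We have
$m_k(1)=1$ and $m_2(r)=1$. We claim that, for $k\geq3$,
\[
 m_k(2r)\leq m_k(r)+m_{k-1}(r).
\]
Divide a sequence of at most $2r$ moves into two consecutive parts of length
at most $r$. If the same disks move in both parts, the bound is clear.
Otherwise, consider the smallest disk that moves in exactly one part. Say it
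moves in the first; the other case is symmetric. During the second part it
stays on one peg, which larger disks can neither enter nor leave. The disks
that move only in the second part are all larger. Once the other disks are
removed, their moves form a legal sequence on $k-1$ pegs. So there are at most
$m_{k-1}(r)$ of them, and the claim follows. By induction,
$m_k(2^j)\leq(j+1)^{k-2}$.

A disk can move only after all the smaller disks on its initial peg have
moved. Given the initial position, the set of disks that move is therefore
determined by the number taken from each peg. With $m=m_k(r)$, at most
$(m+1)^kk^m$ positions can be reached in $r$ moves.
\end{proof}

\begin{proof}[Proof of Theorem~D]
We use the following theorem of Nekrashevych \cite[Theorem~3.3]{Nek10}. If a
group acting faithfully on a locally finite rooted tree contains a non-abelian
free subgroup, then there are a non-abelian free subgroup $F$ and a boundary
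point $\xi$ such that either
\begin{enumerate}[label=(\roman*)]
 \item the stabilizer of $\xi$ in $F$ is trivial; or
 \item $F$ fixes $\xi$ and acts faithfully on every neighbourhood of $\xi$.
\end{enumerate}
In both cases we may take $F$ of rank two.

We argue by induction on $k$. The group $H^{(2)}$ has order two. Let $k\geq3$,
and suppose that $H^{(k)}$ has a non-abelian free subgroup. In case (i), the
Schreier graph of $\xi$ grows exponentially, contrary to
Lemma~\ref{lem:growth}.

In case (ii), let $I\neq\varnothing$ be the set of letters occurring
infinitely often in $\xi$, and put $J:=A\setminus I$. A generator changes at
most one letter, so every point $\eta$ in the orbit of $\xi$ contains all the
letters of $I$. Hence the section of $a_{ij}$ at a sufficiently long prefix of
$\eta$ is trivial unless $i,j\in J$. In all cases it belongs to $H_J$. By the
product identity, the section of any given element of $H^{(k)}$ at a
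sufficiently long prefix of $\xi$ belongs to $H_J$.

Choose a prefix $u$ of $\xi$ which is long enough for both generators of $F$.
Then $F$ fixes $u$, and $\theta_u$ maps $F$ into $H_J$. By (ii), this map is
injective. Since $|J|<k$, this contradicts \eqref{eq:parabolic} and the
induction hypothesis.
\end{proof}

Theorem~B gives a necessary condition for amenability, and we do not claim
that it is sufficient. It gives no information when every level has
conductance at most one. It also leaves open the variants of the game in which
only some moves are allowed.

\begin{prob}
Let $\Theta$ be a connected graph whose vertices are $k\geq4$ pegs. Is the
group generated by the moves $a_{ij}$ along the edges of $\Theta$
non-amenable? It would be enough to treat the path and the star on four
vertices.
\end{prob}

\end{document}
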